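\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[bookmarks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{On the singular set of $2\times 2$ differential inclusions without rank-one connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar maps satisfying $Du\in K$, where $K\subset\R^{2\times2}$ is an arbitrary compact connected set without rank-one connections. We prove that all blow-ups of $u$ are one-homogeneous and that its singular set is at most countable. This is optimal: every countable subset of a disk, even a dense one, is the singular set of such a map. If $K$ is a curve, with no smoothness or nondegeneracy assumption, the singular set is locally finite. Under a polynomial lower bound on the determinant we also find the sharp H\"older exponent of $Du$ for $C^{1,\alpha}$ curves. The same method shows that Lipschitz minimizers of $\int f(\nabla\phi)\,dx$ in the plane are $C^1$ for every strictly convex $f$. The main argument counts the intersections of the graph of $u$ with a generic plane from a suitable family.
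\end{abstract}

\section{Introduction}\label{s:intro}

Consider an open set $\Omega\subset\R^2$ and a weakly differentiable map $u\colon\Omega\to\R^2$ such that
\begin{align}\label{eq:inc}
Du\in K\qquad\text{a.e. in }\Omega,
\end{align}
where $K\subset\R^{2\times2}$ is compact, connected, and has no rank-one connections: $\det(A-B)\neq0$ for all $A\neq B\in K$. Such a map is locally Lipschitz. We describe its \emph{singular set}
\begin{align*}
\mathcal S=\{x\in\Omega\colon u\text{ is not differentiable at }x\}
\end{align*}
without any further assumption on $K$.

\v{S}ver\'ak \cite{sverak} proved that solutions are smooth when $K$ is a smooth closed submanifold which is elliptic, meaning that its tangent spaces contain no rank-one matrices. Without ellipticity, singularities do occur.

\begin{ex}\label{ex:vortex}
Identify $\R^2$ with $\CC$, and let $[z]_c$ and $[z]_a$ be the matrices of $x\mapsto zx$ and $x\mapsto z\bar x$. The map $V(x)=x^2/|x|$ is singular at the origin, and
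\begin{align*}
DV(re^{i\theta})=\tfrac32[e^{i\theta}]_c-\tfrac12[e^{3i\theta}]_a .
\end{align*}
We have $\det([z]_c+[\zeta]_a)=|z|^2-|\zeta|^2$, and $|z^3-\zeta^3|<3|z-\zeta|$ for $z\neq\zeta\in\mathbb S^1$. Hence $\det(A-B)>0$ for all $A\ne B$ in the closed curve $DV(\mathbb S^1)$. Up to a rotation and a dilation, this is the curve associated with the Aviles--Giga functional in \cite{LLP20}; see also \cite[Theorem~1.5]{LL}.
\end{ex}

Lamy, Lorent and Peng \cite[Theorem~1.3]{LLP} considered $C^2$ curves $K$ such that $|\det(A-B)|\geq c|A-B|^4$. They showed that $\mathcal S$ is locally finite and that $Du$ is locally Lipschitz outside $\mathcal S$, and they gave three conditions under which $\mathcal S$ is empty.

The strongest results we know of are those of Lamy and Tione \cite{LT}. They are stated for Lipschitz solutions of
\begin{align}\label{eq:G}
\nabla\cdot G(\nabla\phi)=0,\qquad G\colon\R^2\to\R^2\text{ continuous and strictly monotone},
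\end{align}
a problem which is locally equivalent to \eqref{eq:inc}. In full generality they prove that $\mathcal H^1(\mathcal S)=0$ and that the gradient is continuous on $\Omega\setminus\mathcal S$. If the part of the graph of $G$ where ellipticity fails both from above and from below lies in finitely many disjoint $C^1$ curves, they prove that blow-ups are one-homogeneous and that $\mathcal S$ is locally finite. In particular, they treat inclusions into $C^1$ curves without the quartic bound.

We obtain homogeneity for every $K$, and with it the optimal size of $\mathcal S$. A \emph{blow-up} of $u$ at $x_0$ is a locally uniform limit of $x\mapsto (u(x_0+r_kx)-u(x_0))/r_k$ along a sequence $r_k\to0^+$. A map $v$ is \emph{one-homogeneous} if $v(rx)=rv(x)$ for all $r>0$. We denote the cluster set of $Du$ at $x$, and the set of non-elliptic points of $K$, by
\begin{align*}
K_x&=\bigcap_{r>0}\overline{Du(\Omega\cap B_r(x)\setminus\mathcal S)},
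\\
K_{NE}&=\Big\{A\in K\colon \liminf_{B\to A,\ B\in K\setminus\{A\}}\frac{|\det(B-A)|}{|B-A|^2}=0\Big\}.
\end{align*}
Our main result is the following.

\begin{thm}\label{t:main}
Let $K\subset\R^{2\times2}$ be a compact connected set without rank-one connections, and let $u$ solve \eqref{eq:inc}.
\begin{itemize}
\item[(i)] Every blow-up of $u$, at every point of $\Omega$, is one-homogeneous and $C^1$ away from the origin.
\item[(ii)] The set $\mathcal S$ is at most countable and $Du$ is continuous on $\Omega\setminus\mathcal S$. For every $\e>0$, the set $\{x\in\Omega\colon\diam K_x\geq\e\}$ is locally finite in $\Omega$.
\item[(iii)] For every $x\in\mathcal S$, the set $K_x\cap K_{NE}$ contains a Jordan curve.
\end{itemize}
In particular, $\mathcal S$ is locally finite if $K_{NE}$ does not contain Jordan curves of arbitrarily small diameter, and empty if $K_{NE}$ contains no Jordan curve.
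\end{thm}

We do not claim that the blow-up at a singular point is unique. The next three subsections present the consequences for curves, the optimality of Theorem~\ref{t:main}, and an application to variational problems.

\subsection{Inclusions into curves}

By a \emph{curve} we mean any subset $\Pi\subset\R^{2\times2}$ homeomorphic to a compact interval or to a circle. If $\Pi$ is a $C^1$ submanifold, then $\Pi_{NE}$ is the set of points where the tangent line is spanned by a rank-one matrix. If moreover $\Pi$ is closed and $\Pi_{NE}=\Pi$, the kernel of that matrix defines a loop $\Psi\colon\Pi\to\mathbb{RP}^1=\mathbb S^1/\{\pm1\}$. As in \cite{LLP}, its winding number $\deg(\Psi)\in\frac12\Z$ is the increment of its phase divided by $2\pi$.

\begin{thm}\label{t:curves}
Let $\Pi$ be a curve without rank-one connections, and let $Du\in\Pi$ a.e. in $\Omega$.
\begin{itemize}
\item[(i)] The set $\mathcal S$ is locally finite and $u\in C^1(\Omega\setminus\mathcal S)$.
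\item[(ii)] The set $\mathcal S$ is empty in each of the following cases: $\Pi$ is homeomorphic to an interval; $\Pi_{NE}\neq\Pi$; $\Pi=\Pi_{NE}$ is a closed $C^1$ curve with $|\deg(\Psi)|\notin\{1/2,1\}$.
\item[(iii)] Assume that, for some $c>0$ and $q\geq0$,
\begin{align}\label{eq:detq}
|\det(A-B)|\geq c\,|A-B|^{4+q}\qquad\forall A,B\in\Pi.
\end{align}
Then $Du$ is locally H\"older continuous in $\Omega\setminus\mathcal S$ with exponent $1/(2+q)$. If $\Pi$ is a $C^{1,\alpha}$ submanifold for some $\alpha\in(0,1]$, the exponent can be taken to be $1/(2+q-\alpha)$.
\end{itemize}
\end{thm}

\begin{rem}
The case $\alpha=1$, $q=0$ contains \cite[Theorem~1.3]{LLP}, with $C^{1,1}$ in place of $C^2$. The case $\alpha=1$, $q>0$ gives the $C^{1,1/(1+q)}$ regularity asked for after \cite[Remark~1.5]{LLP}. The exponent is optimal for all $\alpha\in(0,1]$ and $q\ge0$, see \S~\ref{ss:exHolder}. For $C^1$ curves, part $(i)$ is due to \cite{LT}. Here $\Pi$ need not even be rectifiable.
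\end{rem}

\subsection{Prescribed singular sets}

For general $K$, countability is the only restriction on $\mathcal S$.

\begin{thm}\label{t:example}
Let $S\subset B_1$ be any countable set. There exist a compact connected set $K\subset\R^{2\times2}$ without rank-one connections and a solution of \eqref{eq:inc} in $B_1$ whose singular set is exactly $S$.
\end{thm}

Question (Q) in \cite{LT} asks whether Lipschitz solutions of \eqref{eq:G} are $C^1$ outside a closed Lebesgue-negligible set. Taking $S$ dense shows that the answer is negative: a solution may fail to be $C^1$ in every nonempty open set, see Remark~\ref{r:Q}.

\subsection{Strictly convex functionals}

When the monotone field is a gradient there are no singularities at all. The integrand does not have to be differentiable.

\begin{thm}\label{t:var}
Let $f\colon\R^2\to\R$ be strictly convex, and let $\phi\colon\Omega\to\R$ be a locally Lipschitz function such that
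\begin{align*}
\int_\Omega\big(f(\nabla\phi+\nabla\zeta)-f(\nabla\phi)\big)\,dx\geq0\qquad\forall\zeta\in C_c^\infty(\Omega).
\end{align*}
Then $\phi\in C^1(\Omega)$.
\end{thm}

This problem goes back to De Silva and Savin \cite{DS}. Let $\mathcal D_-$ and $\mathcal D_+$ be the sets where the ellipticity of $D^2f$ fails from below and from above. Regularity was proved in \cite{DS} if $\mathcal D_-$ is finite or $\mathcal D_-\cap\mathcal D_+$ is empty, by Lacombe and Lamy \cite{LL} if $\mathcal D_-\cap\mathcal D_+$ is finite, and in \cite{LT}, building on \cite{lacombe}, for a class of one-dimensional sets $\mathcal D_-\cap\mathcal D_+$. The general case is stated as open in \cite{lacombe}. The corresponding statement in dimension four is false \cite{mooney}.

\subsection{Strategy of proof: counting intersections}\label{ss:strategy}

We write $A_1,A_2\in\R^2$ for the rows of a matrix $A$, and $u_1,u_2$ for the components of a map $u$. We call \emph{admissible surface} a set
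\begin{align*}
\Sigma=\{[z]_c+[H(z)]_a\colon z\in\CC\},\qquad H\colon\CC\to\CC\text{ bounded and $1$-Lipschitz},
\end{align*}
such that
\begin{align}\label{eq:adm}
\det(A-B)>0\qquad\text{for all }A,B\in\Sigma\text{ with }A_1\neq B_1.
\end{align}
Since $H$ is $1$-Lipschitz, we have $\det(A-B)\geq0$ for all $A,B\in\Sigma$. We say that $\Sigma$ is \emph{strict} if $\det(A-B)>0$ for all $A\neq B\in\Sigma$. A \emph{$\Sigma$-solution} is a locally Lipschitz map with $Du\in\Sigma$ a.e. Up to a reflection, the set $K$ in Theorem~\ref{t:main} lies in a strict admissible surface. Non-strict surfaces serve to treat nondifferentiable integrands in Theorem~\ref{t:var}. All our regularity results rest on the following statement.

\begin{prop}\label{p:hom}
Let $\Sigma$ be an admissible surface and $v$ a blow-up of a $\Sigma$-solution. Then $v_1$ is one-homogeneous. If $\Sigma$ is strict, then $v$ is one-homogeneous.
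\end{prop}

The idea is as follows. For $M\in\Sigma$ the map $u(x)-Mx$ has nonnegative Jacobian, so all its zeros count with the same sign. Suppose that $u(0)=0$ and that a blow-up at $0$ is not homogeneous. Then, for an open set of $M\in\Sigma$, this map has a zero of positive degree at infinitely many scales. But for generic $M$ the total count in a disk is finite, because it is bounded by the number of zeros of one component on the boundary circle.

Several ingredients come from earlier work. The description of $K$ as a graph over conformal matrices is due to Zhang \cite{zhang}. Comparing $u$ with the linear maps of an extended graph is an idea of Faraco and Sz\'ekelyhidi \cite{FS}. It led to the flatness theorem of \cite{LT}, which we also need and which we extend to non-strict surfaces. The passage from homogeneous blow-ups to isolated singularities is standard, and is used in \cite{LT} too. The new steps are the count across scales in Proposition~\ref{p:hom}, the analysis of homogeneous solutions without smoothness in Lemmas~\ref{l:loop} and~\ref{l:cone}, and the construction behind Theorem~\ref{t:example}. Entropies are not used.

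\subsection{Plan of the article}

Section~\ref{s:adm} collects properties of admissible surfaces, and \S~\ref{s:flat} contains the flatness statement. Proposition~\ref{p:hom} is proved in \S~\ref{s:hom}. Theorems~\ref{t:main}, \ref{t:curves} and~\ref{t:var} are proved in \S~\ref{s:main}, \S~\ref{s:curves} and \S~\ref{s:var}. The examples, including Theorem~\ref{t:example}, are in \S~\ref{s:ex}. Appendix~\ref{a:ext} constructs an admissible surface containing $K$.

\section{Admissible surfaces and degree}\label{s:adm}

\begin{lem}\label{l:basic}
Let $\Sigma$ be an admissible surface.
\begin{itemize}
\item[(a)] A matrix $A$ belongs to $\Sigma$ if and only if $\det(A-M)\geq0$ for all $M\in\Sigma$.
\item[(b)] Locally uniform limits of equi-Lipschitz $\Sigma$-solutions are $\Sigma$-solutions. In particular, blow-ups of a $\Sigma$-solution $u$ are $\Sigma$-solutions, and $Du(x)\in\Sigma$ at every point $x$ where $u$ is differentiable.
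\item[(c)] For $x\in\R^2\setminus\{0\}$ and $y\in\R^2$, there exists $M\in\Sigma$ with $Mx=y$. Its first row $P(x,y):=M_1$ is uniquely determined and depends continuously on $(x,y)$.
\item[(d)] The map $\Sigma\to\R^2$, $M\mapsto M_2$, is open.
\item[(e)] For $p\in\R^2$, the set $\Sigma_p=\{A\in\Sigma\colon A_1=p\}$ is compact and convex. For each $\e>0$ there exists $\kappa>0$ such that
\begin{align*}
|(A-M)x|\geq\kappa|x|\qquad\text{if }x\in\R^2,\ A\in\Sigma_p,\ M\in\Sigma,\ |M_1-p|\geq\e.
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:basic}]
$(a)$ If $A=[z]_c+[\zeta]_a$ satisfies these inequalities, the choice $M=[z]_c+[H(z)]_a$ gives $-|\zeta-H(z)|^2\geq0$, so $A\in\Sigma$. The converse was noted above.

$(b)$ By weak continuity of the Jacobian, the inequality $\det(Du-M)\geq0$ a.e. passes to the limit for each $M\in\Sigma$. Use a countable dense set of matrices $M$ and apply $(a)$.

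$(c)$ The equation $Mx=y$ reads $z=(y-H(z)\bar x)/x$. It has a solution by Brouwer's theorem, and all solutions satisfy $|z|\leq|y|/|x|+\sup|H|$. If $Mx=M'x$ then $\det(M-M')=0$, so $M_1=M_1'$ by \eqref{eq:adm}. Continuity follows from this uniqueness, the bound on $z$, and the closedness of $\Sigma$.

$(d)$ If $M_2=M_2'$ then $\det(M-M')=0$, so $M=M'$ by \eqref{eq:adm}. Since $\Sigma$ is homeomorphic to $\R^2$, the claim follows from invariance of domain.

$(e)$ The first row of $[z]_c+[\zeta]_a$ is $\bar z+\zeta$ and $H$ is bounded, so $\Sigma_p$ is compact. It is convex by $(a)$, because $A\mapsto\det(A-M)$ is affine on $\{A_1=p\}$. If $A,M\in\Sigma$ correspond to $z,z'\in\CC$, the smallest singular value of $A-M$ is $|z-z'|-|H(z)-H(z')|$. On the closed set of pairs $(A,M)$ under consideration, this function is continuous, is positive by \eqref{eq:adm}, and tends to infinity with $|M|$.
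\end{proof}

\begin{rem}\label{r:strict}
If $\Sigma$ is strict then so is $[i]_c\Sigma$. If $u$ is a $\Sigma$-solution then $iu$ is an $[i]_c\Sigma$-solution, with first component $-u_2$. In the strict case, results about the first component therefore apply to both components.
\end{rem}

We use three standard facts about the Brouwer degree, see e.g. \cite{FG}. Let $D$ be an open disk, $w\colon\overline D\to\R^2$ a Lipschitz map, and $y\notin w(\partial D)$. First,
\begin{align}\label{eq:degformula}
\deg(w,D,y)=\int_D\varphi(w)\det Dw\,dx
\end{align}
for any continuous $\varphi$ with unit integral and support in a small enough neighborhood of $y$. Second, if $\det Dw\geq0$ a.e. and $D_1,\dots,D_n\subset D$ are disjoint disks with $y\notin w(\partial D_j)$, then \eqref{eq:degformula} gives
\begin{align}\label{eq:degsum}
\deg(w,D,y)\geq\sum_{j=1}^n\deg(w,D_j,y).
\end{align}
Third, if $w$ is differentiable at $x\in D$ and $\det Dw(x)>0$, then for all small $\rho>0$ we have $w(x)\notin w(\partial B_\rho(x))$ and
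\begin{align}\label{eq:degone}
\deg(w,B_\rho(x),w(x))=1.
\end{align}

\section{Solutions with almost linear first component}\label{s:flat}

For strict surfaces, the next proposition is essentially the flatness theorem of \cite{LT}. We give a direct proof, which also covers the non-strict case.

\begin{prop}\label{p:flat}
Let $\Sigma$ be an admissible surface, $p\in\R^2$ and $\e>0$. There exists $\delta>0$ with the following property. If $u,v$ are Lipschitz $\Sigma$-solutions in $B_1$ such that $\nabla v_1\equiv p$ and $|u-v|\leq\delta$, then $|\nabla u_1(x_0)-p|\leq\e$ at every point $x_0\in B_{1/2}$ where $u$ is differentiable.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:flat}]
Take $\delta=\kappa/8$, with $\kappa$ as in Lemma~\ref{l:basic}$(e)$. For $M\in\Sigma$ and $x\in\overline B_1$, let
\begin{align*}
w^M(x)=u(x)-u(x_0)-M(x-x_0).
\end{align*}
We first show that
\begin{align}\label{eq:degM}
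|M_1-p|\geq\e\quad\Longrightarrow\quad 0\notin w^M(\partial B_1)\ \text{ and }\ \deg(w^M,B_1,0)=1.
\end{align}
Fix $A\in\Sigma_p$ and let $x\in\partial B_1$. Since $Dv$ takes values in the compact convex set $\Sigma_p$, mollifying $v$ shows that $v(x)-v(x_0)=A^x(x-x_0)$ for some $A^x\in\Sigma_p$. For $s\in[0,1]$ we obtain
\begin{align*}
&|(1-s)w^M(x)+s(A-M)(x-x_0)|
\\
&\qquad\geq\big|\big((1-s)A^x+sA-M\big)(x-x_0)\big|-2\delta\geq\frac\kappa2-2\delta>0.
\end{align*}
As $\det(A-M)>0$, homotopy invariance gives \eqref{eq:degM}.

Now define
\begin{align*}
g(x)=P\big(x-x_0,u(x)-u(x_0)\big)\quad\text{for }x\in\overline B_1\setminus\{x_0\},\qquad g(x_0)=\nabla u_1(x_0).
\end{align*}
This map is continuous on $\overline B_1$. At $x_0$ this holds because $g(x_0+re)=P(e,Du(x_0)e+o(1))$ uniformly in $e\in\mathbb S^1$, and $Du(x_0)\in\Sigma$. By \eqref{eq:degM}, we have $|g-p|<\e$ on $\partial B_1$.

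Suppose that $|g(x_0)-p|>\e$, and pick any $t$ with $\e<t<|g(x_0)-p|$. There is a point $x_1\in B_1\setminus\{x_0\}$ with $|g(x_1)-p|=t$, hence a matrix $M\in\Sigma$ with $w^M(x_1)=0$ and $|M_1-p|=t$. Since $M_1\neq\nabla u_1(x_0)$, we have $\det Dw^M(x_0)>0$. By \eqref{eq:degone} there is a disk $D\subset B_1$ centered at $x_0$ such that $x_1\notin\overline D$ and $\deg(w^M,D,0)=1$. We apply \eqref{eq:degformula} in $B_1$ and in $D$, with the same $\varphi\geq0$ satisfying $\varphi(0)>0$, and find
\begin{align*}
\int_{B_1\setminus D}\varphi(w^M)\det(Du-M)\,dx=1-1=0.
\end{align*}
The integrand is nonnegative, so $\det(Du-M)=0$ a.e. near $x_1$. By \eqref{eq:adm}, $\nabla u_1=M_1$ a.e. near $x_1$. Thus the set $\{|\nabla u_1-p|=t\}$ has positive measure. This cannot happen for uncountably many values of $t$, and we have a contradiction.
\end{proof}

\begin{cor}\label{c:flat}
Let $u^k$, $u$ be $\Sigma$-solutions near $x_0$, with $u^k\to u$ uniformly. Assume that $u$ has a blow-up $v$ at $x_0$ with $\nabla v_1\equiv p$. Then for every $\e>0$ there exists $\rho>0$ such that, for all large $k$, we have $|\nabla u^k_1-p|\leq\e$ at every differentiability point of $u^k$ in $B_\rho(x_0)$.

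If $\Sigma$ is strict and $Dv\equiv A$, the same holds with the conclusion $|Du^k-A|\leq\e$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{c:flat}]
Fix a small $r>0$ such that $(u(x_0+r\,\cdot)-u(x_0))/r$ is within $\delta/2$ of $v$ in $B_1$. For large $k$, Proposition~\ref{p:flat} applies to $(u^k(x_0+r\,\cdot)-u(x_0))/r$, and we take $\rho=r/2$. The last statement follows from Remark~\ref{r:strict}.
\end{proof}

\section{Homogeneity of blow-ups: proof of Proposition~\ref{p:hom}}\label{s:hom}

We begin with a version of Crofton's formula.

\begin{lem}\label{l:crofton}
Let $h\colon\partial B_R\to\R$ be Lipschitz. For a.e. $\xi\in\R^2$, the equation $h(x)=\xi\cdot x$ has finitely many solutions $x\in\partial B_R$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:crofton}]
For $(\theta,\tau)\in[0,2\pi)\times\R$ let $\Phi(\theta,\tau)=(R^{-1}h(Re^{i\theta})+i\tau)e^{i\theta}$. The solutions $x=Re^{i\theta}$ are in bijection with $\Phi^{-1}(\xi)$. The map $\Phi$ is Lipschitz on bounded sets and $|\Phi(\theta,\tau)|\geq|\tau|$, so the area formula gives
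\begin{align*}
\int_{B_L}\#\Phi^{-1}(\xi)\,d\xi\leq\int_0^{2\pi}\!\!\int_{-L}^L|\det D\Phi|\,d\tau\,d\theta<\infty
\end{align*}
for every $L>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hom}]
We may assume that $u$ is a $\Sigma$-solution near $\overline B_R$, that $u(0)=0$, and that $u^k(x)=u(r_kx)/r_k$ converges locally uniformly to $v$. By Remark~\ref{r:strict} it suffices to treat $v_1$. We show that
\begin{align}\label{eq:euler}
\nabla v_1(x)\cdot x=v_1(x)
\end{align}
at every point $x\neq0$ where $v$ is differentiable. This implies that $r\mapsto v_1(re)/r$ is constant on $(0,\infty)$ for almost every $e\in\mathbb S^1$, hence for every $e$.

Suppose that \eqref{eq:euler} fails at such a point $x_0$. By Lemma~\ref{l:basic}$(c)$ there is $A\in\Sigma$ with $Ax_0=v(x_0)$. Then $A_1\neq\nabla v_1(x_0)$. Since $Dv(x_0)\in\Sigma$, this gives $\det(Dv(x_0)-A)>0$. By \eqref{eq:degone} there is a disk $D$ centered at $x_0$, with $0\notin\overline D$, such that $v(x)-Ax$ does not vanish on $\partial D$ and has degree $1$ in $D$ with respect to $0$.

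These two properties are stable under uniform perturbations. They therefore hold for $u^k(x)-Mx$, for all $M$ in a neighborhood $\mathcal U$ of $A$ in $\Sigma$ and all $k\geq k_0$, with $k_0$ independent of $M$. After passing to a subsequence, the disks $r_kD$ are pairwise disjoint and contained in $B_R$, and the maps $w^M(x)=u(x)-Mx$ satisfy
\begin{align}\label{eq:scales}
0\notin w^M(\partial(r_kD)),\qquad\deg(w^M,r_kD,0)=1\qquad\forall k\geq1,\ \forall M\in\mathcal U.
\end{align}

By Lemma~\ref{l:basic}$(d)$, the second rows of the matrices in $\mathcal U$ cover an open set. By Lemma~\ref{l:crofton} we can thus fix $M\in\mathcal U$ such that the second component $u_2(x)-M_2\cdot x$ of $w^M$ has a finite number $N$ of zeros on $\partial B_R$.

For all but finitely many $t\in\R$, the point $y=(t,0)$ is not in $w^M(\partial B_R)$. Between two consecutive zeros of its second component, the loop $(w^M-y)|_{\partial B_R}$ stays in a half-plane bounded by the horizontal axis, so its phase changes by at most $\pi$. (If $N=0$, the whole loop stays in such a half-plane.) Hence
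\begin{align*}
\deg(w^M,B_R,y)\leq N/2.
\end{align*}
On the other hand, if $t$ is small enough, \eqref{eq:scales} gives $\deg(w^M,r_kD,y)=1$ for $k=1,\dots,N+1$. Since $\det Dw^M\geq0$ a.e., \eqref{eq:degsum} implies $\deg(w^M,B_R,y)\geq N+1$. This contradiction proves \eqref{eq:euler}.
\end{proof}

\begin{lem}\label{l:C1}
If $v$ is a one-homogeneous $\Sigma$-solution in $\R^2$, then $v_1\in C^1(\R^2\setminus\{0\})$. If $\Sigma$ is strict, then $v\in C^1(\R^2\setminus\{0\})$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:C1}]
Almost everywhere we have $Dv(x)\in\Sigma$ and $Dv(x)x=v(x)$, so $\nabla v_1(x)=P(x,v(x))$. The right-hand side is continuous for $x\neq0$. For $v_2$, use Remark~\ref{r:strict}.
\end{proof}

\section{The singular set: proof of Theorem~\ref{t:main}}\label{s:main}

\subsection{Gradients of homogeneous solutions}

\begin{lem}\label{l:loop}
Let $\Sigma$ be a strict admissible surface and $v$ a one-homogeneous $\Sigma$-solution in $\R^2$ which is not linear. Let $A(\theta)=Dv(e^{i\theta})$ and $\Lambda=A(\R)$.
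\begin{itemize}
\item[(a)] The set $\Lambda$ contains a Jordan curve.
\item[(b)] If $A$ is not constant in any neighborhood of $\theta_0$, there exist $\theta_k\to\theta_0$ with $A(\theta_k)\neq A(\theta_0)$ and a matrix $T$ such that
\begin{align*}
\frac{A(\theta_k)-A(\theta_0)}{|A(\theta_k)-A(\theta_0)|}\to T,\qquad Te^{i\theta_0}=0.
\end{align*}
Consequently $\Lambda_{NE}=\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:loop}]
By Lemma~\ref{l:C1}, $A$ is a continuous nonconstant loop, and $v(e^{i\theta})=A(\theta)e^{i\theta}$.

$(a)$ Suppose that $\Lambda$ contains no Jordan curve. Then it has empty interior in $\Sigma$, which is homeomorphic to $\R^2$. Moreover, as a continuous image of a circle, $\Lambda$ is a locally connected continuum. A locally connected continuum without Jordan curves is a dendrite, and dendrites are contractible, being absolute retracts \cite{borsuk}.

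Let $M\in\Sigma\setminus\Lambda$ and $w(x)=v(x)-Mx$. We have $\det(B-M)>0$ for all $B\in\Lambda$. Contracting the loop $A$ inside $\Lambda$ therefore deforms $w(e^{i\theta})=(A(\theta)-M)e^{i\theta}$, through nonvanishing loops, into a linear map with positive determinant. So $\deg(w,B_1,0)=1$. By homogeneity, for each $y\in\R^2$ we have $\deg(w,B_R,y)=1$ for large $R$. As $\det Dw>0$ in $\R^2\setminus\{0\}$, it follows from \eqref{eq:degsum} and \eqref{eq:degone} that $w$ is injective in $\R^2\setminus\{0\}$.

Now pick $x_0,x_1\neq0$ with $Dv(x_0)\neq Dv(x_1)$, and let $h=x_1-x_0$. The map $x\mapsto v(x+h)-v(x)$ is $C^1$ near $x_0$, with positive Jacobian at $x_0$. It thus maps a small neighborhood of $x_0$ onto an open set $O$. The set $\{M\in\Sigma\colon Mh\in O\}$ is open in $\Sigma$, and nonempty by Lemma~\ref{l:basic}$(c)$, so it contains some $M\notin\Lambda$. For this $M$ we have $w(x+h)=w(x)$ at some $x$ close to $x_0$, which contradicts injectivity.

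$(b)$ Let $\theta_k$ maximize $|A-A(\theta_0)|$ on $[\theta_0-1/k,\theta_0+1/k]$. The function
\begin{align*}
\theta\mapsto v(e^{i\theta})-A(\theta_0)e^{i\theta}=(A(\theta)-A(\theta_0))e^{i\theta}
\end{align*}
vanishes at $\theta_0$ and has derivative $(A(\theta)-A(\theta_0))ie^{i\theta}$. Therefore
\begin{align*}
|(A(\theta_k)-A(\theta_0))e^{i\theta_k}|\leq\frac1k|A(\theta_k)-A(\theta_0)|,
\end{align*}
and we obtain $T$ along a subsequence. Note that $\det T=0$. Every $B\in\Lambda$ is of the form $A(\theta_0)$ with $\theta_0$ as in $(b)$: take a boundary point of $\{A=B\}$. Hence $\Lambda_{NE}=\Lambda$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $K$ is connected and has no rank-one connections, $\det(A-B)$ has a constant sign for $A\neq B\in K$ \cite[Lemma~1]{sverak}. Replacing $u_2$ by $-u_2$ if necessary, we assume that it is positive. By Lemma~\ref{l:ext}, $K$ is contained in a strict admissible surface $\Sigma$. Part $(i)$ then follows from Proposition~\ref{p:hom} and Lemma~\ref{l:C1}.

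Apply Corollary~\ref{c:flat} to the constant sequence $u^k=u$. It shows that if $u$ has one linear blow-up $x\mapsto Ax$ at $x_0$, then $Du(x)\to A$ as $x\to x_0$ in $\Omega\setminus\mathcal S$, and so $u$ is differentiable at $x_0$. This has two consequences. First, $Du$ is continuous on $\Omega\setminus\mathcal S$, so it takes all its values in $K$, and $K_x\subset K$ for all $x$. Second, no blow-up at a point of $\mathcal S$ is linear.

Let $v$ be a blow-up at any point $x_0\in\Omega$, along radii $r_k$, and let $e\in\mathbb S^1$. By $(i)$, $v$ is differentiable at $e$. We apply Corollary~\ref{c:flat} at the point $e$ to the rescaled maps converging to $v$. For each $\e>0$ it gives $\rho>0$ such that
\begin{align}\label{eq:near}
|Du-Dv(e)|\leq\e/3\qquad\text{in }B_{\rho r_k}(x_0+r_ke)\setminus\mathcal S,\quad\text{for all large }k.
\end{align}
In particular $Dv(\mathbb S^1)\subset K_{x_0}\subset K$. If $x_0\in\mathcal S$ then $v$ is not linear, and Lemma~\ref{l:loop} shows that $Dv(\mathbb S^1)$ lies in $K_{NE}$ and contains a Jordan curve. This proves $(iii)$.

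Finally, suppose that $x_k\to x_0\in\Omega$, with $x_k\neq x_0$ and $\diam K_{x_k}\geq\e$. Let $r_k=|x_k-x_0|$. Along a subsequence, these radii define a blow-up $v$ at $x_0$, and $(x_k-x_0)/r_k\to e\in\mathbb S^1$. For large $k$ the point $x_k$ belongs to the open disk in \eqref{eq:near}, so $\diam K_{x_k}\leq2\e/3$, a contradiction. Thus $\{\diam K_x\geq\e\}$ is locally finite. By $(iii)$ we have $\diam K_x>0$ for all $x\in\mathcal S$, so $\mathcal S$ is at most countable.
\end{proof}

\section{Inclusions into curves: proof of Theorem~\ref{t:curves}}\label{s:curves}

\subsection{The singular set}

The only Jordan curve which can be contained in $\Pi$ is $\Pi$ itself. Part $(i)$ and the first two cases of part $(ii)$ therefore follow from Theorem~\ref{t:main}.

For the third case, let $\Pi=\Pi_{NE}$ be a closed $C^1$ curve and assume $\mathcal S\neq\emptyset$. A blow-up $v$ at a singular point gives a nonconstant loop $A(\theta)=Dv(e^{i\theta})$ in $\Pi$. Write
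\begin{align*}
\Psi(A(\theta))=\{\pm e^{i(\theta-\sigma(\theta))}\},\qquad\sigma\in C^0(\R;\R),
\end{align*}
and let $U\subset\R$ be the open set where $A$ is locally constant. The matrix $T$ in Lemma~\ref{l:loop}$(b)$ is tangent to $\Pi$, so $\sigma\in\pi\Z$ outside $U$. In $U$ we have $\sigma'=1$. The length of each component of $U$ is thus a multiple of $\pi$.

Since $A$ is continuous and nonconstant, either $U$ is empty, or it consists of one interval of length $\pi$ per period. Hence $\sigma(2\pi)-\sigma(0)\in\{0,\pi\}$, and $\deg(\Psi\circ A)\in\{1,1/2\}$. This number is an integer multiple of $\deg(\Psi)\in\frac12\Z$, so $|\deg(\Psi)|\in\{1/2,1\}$. This completes the proof of $(ii)$.

\subsection{The H\"older estimate}

Here we use a theorem of Korobkov \cite{korobkov}. We state it in a form whose equivalence with the local version is proved in \cite[Proposition~2.1]{DP}.

\begin{thm}[Korobkov]\label{t:kor}
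Let $D\subset\R^2$ be an open disk, and let $\phi\in C^1(D)$ be such that $\nabla\phi(D)$ has empty interior. For each $x\in D$, either $\nabla\phi$ is constant near $x$, or there is a line $\ell\ni x$ such that $\nabla\phi$ is constant on $\ell\cap D$.
\end{thm}

In the next lemma, $\alpha=0$ stands for an arbitrary curve, and $\alpha\in(0,1]$ for a $C^{1,\alpha}$ curve.

\begin{lem}\label{l:holder}
Let $\Pi$ be a curve without rank-one connections, and let $u\in C^1(B_3;\R^2)$ satisfy $Du\in\Pi$. Let $x,y\in B_1$ with $d=|x-y|\leq1/32$, and let $\omega=\diam Du([x,y])$. Then there exist $A,B\in\Pi$ such that
\begin{align*}
|A-B|=\omega\qquad\text{and}\qquad|\det(A-B)|\leq C\,d\,\omega^{2+\alpha},
\end{align*}
where $C$ depends only on $\Pi$ and $\alpha$.
\end{lem}

Together with \eqref{eq:detq}, this gives $|Du(x)-Du(y)|^{2+q-\alpha}\leq (C/c)|x-y|$. Part $(iii)$ of Theorem~\ref{t:curves} follows by rescaling disks contained in $\Omega\setminus\mathcal S$.

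\begin{proof}[Proof of Lemma~\ref{l:holder}]
The map $M\mapsto M_1$ is injective on $\Pi$. Its image is thus a planar arc or Jordan curve, which has empty interior, and $\nabla u_1$ determines $Du$. By Theorem~\ref{t:kor}, every point $z\in B_3$ near which $Du$ is not constant lies on a line $\ell_z$ such that $Du$ is constant on $\ell_z\cap B_3$.

We may assume $\omega>0$. Replace $[x,y]$ by a shortest subsegment with the same value of $\omega$, which does not increase $d$. Then $A=Du(x)$ and $B=Du(y)$ satisfy $|A-B|=\omega$, and $Du$ is not constant near $x$ nor near $y$. Let $E=Du([x,y])$.

Choose orthonormal coordinates $(s,t)$ centered at $x$, such that $\ell_x=\{t=0\}$ and $y\in\{t>0\}$. The square $[-1,1]^2$ is contained in the domain of $u$. As $A\neq B$, the line $\ell_y$ does not meet $[-1,1]\times\{0\}$. It is therefore the graph of an affine function $g$ which is positive on $[-1,1]$. Since $|y-x|\leq d\leq1/2$, this forces $g\leq4d$ on $[-1,1]$. We claim that
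\begin{align}\label{eq:trap}
Du\in E\qquad\text{in }Z=\{|s|\leq1,\ 0\leq t\leq g(s)\}.
\end{align}
Indeed, let $z\in Z$ with $Du(z)\notin\{A,B\}$. Replace $z$ by the lowest point of $Z$ on the same vertical line where $Du$ takes the same value. Then $Du$ is not constant near $z$. The line $\ell_z$ meets neither the top nor the bottom side of $Z$, so it passes between them and crosses $[x,y]$. This proves \eqref{eq:trap}.

For $\nu\in\mathbb S^1$ let $\omega_\nu=\max_{M\in E}|(M-A)^T\nu|\leq\omega$. The map $w(z)=u(z)-u(x)-A(z-x)$ vanishes on the bottom side of $Z$. Integrating vertically and using \eqref{eq:trap}, we get $|\nu\cdot w|\leq4d\,\omega_\nu$ on the top side. That side has length at least $2$, and $Dw=B-A$ on it. So its unit direction $e$ satisfies
\begin{align*}
|\nu\cdot(B-A)e|\leq4d\,\omega_\nu\qquad\forall\nu\in\mathbb S^1.
\end{align*}
Computing the determinant in the bases $(e,ie)$ and $(\nu,i\nu)$, we deduce
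\begin{align}\label{eq:detnu}
|\det(B-A)|\leq8d\,\omega_\nu\,\omega_{i\nu}\leq8d\,\omega\,\omega_\nu\qquad\forall\nu\in\mathbb S^1.
\end{align}
This settles the case $\alpha=0$.

If $\Pi$ is $C^{1,\alpha}$, every $M\in E$ lies within $C\omega^{1+\alpha}$ of the line through $A$ and $B$. It suffices to check this for small $\omega$. In that case $E$ is a subarc of length at most $2\omega$, along which the unit tangent varies by at most $C\omega^\alpha$, and the claim follows since $|A-B|=\omega$. As $|M-A|\leq|B-A|$, we obtain $\omega_\nu\leq|(B-A)^T\nu|+C\omega^{1+\alpha}$. Choose $\nu$ such that $|(B-A)^T\nu|$ is the smallest singular value of $B-A$, which is at most $\sqrt2\,|\det(B-A)|/\omega$. Then \eqref{eq:detnu} becomes
\begin{align*}
|\det(B-A)|\leq8\sqrt2\,d\,|\det(B-A)|+8Cd\,\omega^{2+\alpha},
\end{align*}
and the first term is absorbed because $8\sqrt2\,d<1/2$.
\end{proof}

\section{Strictly convex functionals: proof of Theorem~\ref{t:var}}\label{s:var}

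\subsection{Reduction to a differential inclusion}

We work in a disk $D\subset\subset\Omega$, in which $|\nabla\phi|\leq L$. We first recall why there exists $\xi\in L^\infty(D;\R^2)$ such that
\begin{align}\label{eq:EL}
\nabla\cdot\xi=0,\qquad\xi\in\partial f(\nabla\phi)\quad\text{a.e. in }D.
\end{align}
Let $f'(p;h)$ denote the one-sided directional derivative. The functional $\eta\mapsto\int_Df'(\nabla\phi;\eta)\,dx$ is sublinear and continuous on $L^1(D;\R^2)$. By minimality it is nonnegative on gradients of test functions. By the Hahn--Banach theorem it dominates a linear form $\eta\mapsto\int_D\xi\cdot\eta\,dx$ which vanishes on these gradients. Testing with $\eta=h\mathbf 1_F$, for $h\in\mathbb Q^2$ and measurable $F\subset D$, gives $\xi\cdot h\leq f'(\nabla\phi;h)$ a.e. This proves \eqref{eq:EL}.

Next we modify $f$ outside $B_{L+1}$, which does not affect \eqref{eq:EL}. For large $\mu$, the function $Q(p)=\frac\mu2(|p|^2-(L+\frac32)^2)$ satisfies $Q<f$ on $\overline B_{L+1}$ and $Q>f$ on $\partial B_{L+2}$. Replace $f$ by $\max(f,Q)$ in $B_{L+2}$ and by $Q$ elsewhere, then divide $f$ and $\xi$ by $\mu$. The new function $f$ is strictly convex, and $\nabla f(p)=p$ for large $|p|$. Define
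\begin{align*}
\Sigma^f=\{A\in\R^{2\times2}\colon -iA_2\in\partial f(A_1)\}.
\end{align*}
The matrix with rows $p$ and $i\eta$ has determinant $p\cdot\eta$. It equals $[z]_c+[\zeta]_a$ with $2\bar z=p+\eta$ and $2\zeta=p-\eta$. Every $z\in\CC$ is attained on $\Sigma^f$, as one sees by minimizing $f(p)+|p|^2/2-2\bar z\cdot p$. Monotonicity of $\partial f$ shows that $\zeta$ is a $1$-Lipschitz function of $z$, and this function is bounded thanks to our modification. Strict convexity gives \eqref{eq:adm}. So $\Sigma^f$ is an admissible surface.

By \eqref{eq:EL} there is a Lipschitz function $\psi$ in $D$ with $\nabla\psi=i\xi$, and $u=(\phi,\psi)$ is a $\Sigma^f$-solution.

\subsection{Homogeneous solutions}

In contrast with Example~\ref{ex:vortex}, we have the following.

\begin{lem}\label{l:cone}
If $v$ is a one-homogeneous $\Sigma^f$-solution in $\R^2$, then $v_1$ is linear.
\end{lem}

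\begin{proof}[Proof of Lemma~\ref{l:cone}]
A rotation of the variables replaces $f$ by a function with the same properties. It is therefore enough to show that $\nabla v_1$ is constant in the upper half-plane. Let $a(t)=v_1(t,1)$ and $b(t)=v_2(t,1)$. The function $b$ is Lipschitz, and $a$ is $C^1$ by Lemma~\ref{l:C1}. We must show that $a'$ is constant.

By homogeneity and Lemma~\ref{l:basic}$(b)$, for every $t$ and every differentiability point $s$ of $b$, we have
\begin{align*}
p(t)&:=\nabla v_1(t,1)=\big(a'(t),\,a(t)-ta'(t)\big),
\\
\eta(s)&:=-i\nabla v_2(s,1)=\big(b(s)-sb'(s),\,-b'(s)\big)\in\partial f(p(s)).
\end{align*}
Define
\begin{align*}
R(t)&=f(p(t))-b(t)a'(t)+\int_0^ta'(r)b'(r)\,dr,
\\
I(s,t)&=\int_s^t\big(b'(r)-b'(s)\big)\big(a'(t)-a'(r)\big)\,dr.
\end{align*}
Expanding the scalar product gives
\begin{align*}
\eta(s)\cdot(p(t)-p(s))=b(s)\big(a'(t)-a'(s)\big)+b'(s)\int_s^t\big(a'(t)-a'(r)\big)\,dr,
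\end{align*}
and therefore
\begin{align}\label{eq:bregman}
f(p(t))-f(p(s))-\eta(s)\cdot(p(t)-p(s))=R(t)-R(s)+I(s,t).
\end{align}
The left-hand side is nonnegative. On a bounded interval we have $|I(s,t)|\leq C|t-s|\,m(|t-s|)$, where $m$ is a continuous modulus of continuity of $a'$. So
\begin{align*}
R(t)-R(s)\geq-C|t-s|\,m(|t-s|)
\end{align*}
for all $t$ and almost all $s$ in that interval, and then for all $s,t$ by continuity. Exchanging $s$ and $t$ shows that $R'\equiv0$. Now \eqref{eq:bregman} and strict convexity imply
\begin{align}\label{eq:Ipos}
I(s,t)>0\qquad\text{whenever $b'(s)$ exists and }a'(t)\neq a'(s).
\end{align}

Suppose that $a'$ is not constant. Then there are $t_0<t_1$ such that $a'$ lies strictly between $a'(t_0)$ and $a'(t_1)$ on $(t_0,t_1)$. Property \eqref{eq:Ipos}, which is all we use from now on, is invariant under $(a,b)\mapsto(-a,-b)$. We may thus assume that the weights
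\begin{align*}
w_-=a'-a'(t_0),\qquad w_+=a'(t_1)-a'
\end{align*}
are both positive on $(t_0,t_1)$. For $s\in(t_0,t_1)$, consider the weighted averages of $b'$ to the left and to the right of $s$,
\begin{align*}
\beta_-(s)=\frac{\int_{t_0}^sb'w_-\,dr}{\int_{t_0}^sw_-\,dr},
\qquad
\beta_+(s)=\frac{\int_s^{t_1}b'w_+\,dr}{\int_s^{t_1}w_+\,dr}.
\end{align*}
The inequalities $I(s,t_0)>0$ and $I(s,t_1)>0$ say exactly that
\begin{align*}
b'<\beta_-\quad\text{and}\quad b'<\beta_+\qquad\text{a.e. in }(t_0,t_1).
\end{align*}
The functions $\beta_\pm$ are locally Lipschitz in $(t_0,t_1)$, and almost everywhere
\begin{align*}
\beta_-'=\frac{w_-\,(b'-\beta_-)}{\int_{t_0}^sw_-\,dr}<0,
\qquad
\beta_+'=\frac{w_+\,(\beta_+-b')}{\int_s^{t_1}w_+\,dr}>0.
\end{align*}
Fix $s\in(t_0,t_1)$. For a.e. $r\in(t_0,s)$ we have $b'(r)<\beta_+(r)<\beta_+(s)$, and averaging gives $\beta_-(s)<\beta_+(s)$. For a.e. $r\in(s,t_1)$ we have $b'(r)<\beta_-(r)<\beta_-(s)$, and averaging gives $\beta_+(s)<\beta_-(s)$. This is a contradiction.
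\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:var}]
Let $x_0\in D$, and let $v$ be a blow-up of $u=(\phi,\psi)$ at $x_0$. By Proposition~\ref{p:hom}, $v_1$ is one-homogeneous. The second component might not be, so we average it over dilations:
\begin{align*}
\psi^n(x)=\frac1n\int_0^ne^{-s}v_2(e^sx)\,ds.
\end{align*}
Since $\nabla v_1$ is invariant under dilations and subdifferentials are closed and convex, the maps $(v_1,\psi^n)$ are $\Sigma^f$-solutions. They are equi-Lipschitz, vanish at $0$, and satisfy
\begin{align*}
|e^{-t}\psi^n(e^tx)-\psi^n(x)|\leq\frac{2|t|}{n}\,\|\nabla v_2\|_\infty|x|\qquad\forall t\in\R.
\end{align*}
By Lemma~\ref{l:basic}$(b)$, a subsequence converges to a one-homogeneous $\Sigma^f$-solution with first component $v_1$. Lemma~\ref{l:cone} shows that $\nabla v_1$ is a constant $p$. Corollary~\ref{c:flat}, applied to the constant sequence $u^k=u$, gives $\|\nabla\phi-p\|_{L^\infty(B_\rho(x_0))}\to0$ as $\rho\to0$. Thus $\nabla\phi$ has an essential limit at every point of $D$, and $\phi\in C^1(D)$.
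\end{proof}

\section{Examples}\label{s:ex}

\subsection{Prescribed singular sets: proof of Theorem~\ref{t:example}}

We start from the holomorphic map $x^2/2$ and insert small copies of the map $V$ of Example~\ref{ex:vortex}, one at a time. The model for this operation is $U=x^2/2+\tau V$, with $\tau>0$. Let $a=3\tau/2$. For nonzero $x=re^{i\theta}$ and $y=r'e^{i\theta'}$ we have
\begin{align}
&\det(DU(x)-DU(y))\nonumber
\\
&\qquad=(r-r')^2+(r+a)(r'+a)|e^{i\theta}-e^{i\theta'}|^2-\frac{a^2}9|e^{3i\theta}-e^{3i\theta'}|^2\nonumber
\\
&\qquad\geq(r-r')^2+rr'|e^{i\theta}-e^{i\theta'}|^2=|x-y|^2.\label{eq:model}
\end{align}

\begin{lem}\label{l:insert}
Let $F\subset B_1$ be finite, and let $u\colon B_1\to\R^2$ be Lipschitz, smooth outside $F$, and such that
\begin{align}\label{eq:quant}
\det(Du(x)-Du(y))\geq c\,|x-y|^2\qquad\forall x,y\in B_1\setminus F.
\end{align}
Let $x_0\in B_1\setminus F$, $0<c'<c$ and $\e>0$. There exists a Lipschitz map $\psi$, compactly supported in $B_1$ and smooth outside $x_0$, such that:
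\begin{itemize}
\item $\|D\psi\|_\infty\leq\e$;
\item $u+\psi$ satisfies \eqref{eq:quant} with $c'$ and $F\cup\{x_0\}$ in place of $c$ and $F$;
\item $\psi(x)-NV(L(x-x_0))$ is smooth near $x_0$, for some matrices $L,N$ with positive determinant.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:insert}]
We translate the domain so that $x_0=0$. Write $u(x)=u(0)+Du(0)x+Q(x)+R(x)$, where $Q$ is a homogeneous quadratic map and $R=O(|x|^3)$. From \eqref{eq:quant} we get $\det DQ(x)\geq c|x|^2$.

We first put $Q$ in normal form. The last inequality shows that every nontrivial linear combination of $D^2Q_1$ and $D^2Q_2$ is invertible. So these two matrices span a plane in the space of symmetric matrices. Let $X\neq0$ be a symmetric matrix orthogonal to that plane. If $Xe\cdot e=0$ for some $e\neq0$, the singular matrix $e\otimes e$ would belong to the plane. Hence $X$ is definite, and we may take it positive. With $L=X^{-1/2}$, the components of $Q\circ L^{-1}$ are harmonic. Therefore $Q(x)=N'\big((Lx)^2/2\big)$ for some matrix $N'$, where the square is the complex one, and $\det N'>0$ because $\det DQ(x)>0$ for $x\ne0$.

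Let $W(x)=N'V(Lx)$. By \eqref{eq:model}, for all $\tau>0$ and $x,y\neq0$,
\begin{align}
\det\big(D(Q+\tau W)(x)-D(Q+\tau W)(y)\big)&\geq\det N'\det L\;|L(x-y)|^2\nonumber
\\
&=\det DQ(x-y)\geq c|x-y|^2.\label{eq:model2}
\end{align}
Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ in $B_1$, and for small $\rho>0$ set
\begin{align*}
\psi(x)=\chi(x/\rho)\big(\rho^2W(x)-R(x)\big).
\end{align*}
With constants $C$ independent of $\rho$, we have $|D\psi|\leq C\rho^2$, and $|D^2\psi|\leq C\rho$ outside $B_{\rho/2}$. These two bounds imply
\begin{align}\label{eq:Dpsi}
|D\psi(x)-D\psi(y)|\leq C\rho\,|x-y|\qquad\text{if }x,y\neq0\text{ and }\max(|x|,|y|)\geq\rho.
\end{align}
The first and third properties hold for small $\rho$, with $N=\rho^2N'$.

It remains to check the determinant inequality for a pair $x,y$, say with $|x|\leq|y|$. If $|y|<\rho$, it is \eqref{eq:model2}. If $|x|\geq2\rho$, it is \eqref{eq:quant}. Otherwise $|x|<2\rho$ and $|y|\geq\rho$. Since $Du$ is bounded, and smooth near $0$, we then have $|Du(x)-Du(y)|\leq C|x-y|$. Together with \eqref{eq:Dpsi}, this shows that adding $\psi$ changes the determinant by at most $C\rho|x-y|^2$. We conclude by choosing $\rho$ small.
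\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:example}]
Let $x_1,x_2,\dots$ enumerate $S$ without repetition. The map $u^0(x)=x^2/2$ satisfies \eqref{eq:quant} with $c=1$ and $F=\emptyset$. Applying Lemma~\ref{l:insert} successively at the points $x_n$, we obtain maps $u^n=u^{n-1}+\psi^n$ with $\|D\psi^n\|_\infty\leq2^{-n}$, which satisfy \eqref{eq:quant} with constants $c_n>1/2$. They converge to a Lipschitz map $u$, and $Du^n$ converges uniformly on $B_1\setminus S$. So $u$ is differentiable at every point of $B_1\setminus S$, the gradient $Du$ is continuous on that set, and
\begin{align}\label{eq:half}
\det(Du(x)-Du(y))\geq\tfrac12|x-y|^2\qquad\forall x,y\in B_1\setminus S.
\end{align}
Let $K$ be the closure of $Du(B_1\setminus S)$. It is compact. It is also connected, because the complement of a countable set in a disk is connected.

Each element of $K$ is a cluster value of $Du|_{B_1\setminus S}$ at some point $x\in\overline B_1$. If $x\notin S$, there is only one cluster value at $x$, by uniform convergence. For the same reason $Du-D\psi^n$ has a limit at $x_n$. The cluster values at $x_n$ therefore form a translate of $N\,DV(\mathbb S^1)L$, for some matrices $L,N$ with positive determinant.

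Let $A\neq B\in K$. If they are cluster values at two different points, then $\det(A-B)>0$ by \eqref{eq:half}. Otherwise they are cluster values at the same point $x_n$, and $\det(A-B)>0$ by Example~\ref{ex:vortex}. So $K$ has no rank-one connections. Finally, $Du$ has no limit at $x_n$, so $x_n\in\mathcal S$ by Theorem~\ref{t:main}$(ii)$. Hence $\mathcal S=S$.
\end{proof}

\begin{rem}\label{r:Q}
Let $\Sigma\supset K$ be a strict admissible surface, given by Lemma~\ref{l:ext}. The first-row map $z\mapsto\bar z+H(z)$ is continuous, injective and proper, hence a homeomorphism of the plane. The formula $G(A_1)=-iA_2$, for $A\in\Sigma$, thus defines a continuous field on $\R^2$. It is strictly monotone, since $(G(A_1)-G(B_1))\cdot(A_1-B_1)=\det(A-B)$. The function $\phi=u_1$ solves \eqref{eq:G}, and $u$ is $C^1$ in any open set where $\phi$ is. If $S$ is dense, $\phi$ is therefore not $C^1$ in any nonempty open set.
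\end{rem}

\subsection{Optimality of the H\"older exponent}\label{ss:exHolder}

The following family extends the example in \cite[Remark~1.5]{LLP}. Let $\alpha\in(0,1]$, $q\geq0$ and $m=2+q-\alpha\geq1$. Define a $C^{1,\alpha}$ curve $\Pi=\gamma([0,1])$ by $\gamma(0)=0$ and
\begin{align*}
\gamma'(\tau)=(1,\tau^\alpha)\otimes(1,-\tau^m).
\end{align*}
For $0\leq a<b\leq1$, the Cauchy--Binet formula gives
\begin{align*}
-\det(\gamma(b)-\gamma(a))=\iint_{a<\sigma<\tau<b}(\tau^\alpha-\sigma^\alpha)(\tau^m-\sigma^m)\,d\sigma\,d\tau.
\end{align*}
The integrand is at least $\alpha\tau^{\alpha+m-2}(\tau-\sigma)^2\geq\alpha(\tau-\sigma)^{2+q}$, so $\Pi$ satisfies \eqref{eq:detq}.

In the sector $\{x=(s,t)\colon|s|<t\}$, let $\vartheta(x)=(\max(s,0)/t)^{1/m}$ and $u(x)=\gamma(\vartheta(x))x$. For $s>0$ we have $\gamma'(\vartheta(x))x=0$, and it follows that $Du=\gamma(\vartheta)\in\Pi$ in the whole sector. This gradient is continuous, and its H\"older exponent at the points $(0,t)$ is exactly $1/m=1/(2+q-\alpha)$.

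\appendix

\section{Extension to a strict admissible surface}\label{a:ext}

Extensions of this kind also appear in \cite[\S~3]{LT}. The proof below is a variation on the classical proof of Kirszbraun's theorem.

\begin{lem}\label{l:ext}
Let $K\subset\R^{2\times2}$ be a nonempty compact set such that $\det(A-B)>0$ for all $A\neq B\in K$. Then $K$ is contained in a strict admissible surface.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:ext}]
The assumption means that $K=\{[z]_c+[h(z)]_a\colon z\in F\}$, where $F\subset\CC$ is compact and $|h(z)-h(z')|<|z-z'|$ for $z\neq z'\in F$. We need a bounded extension of $h$ to $\CC$ which satisfies the same strict inequality.

Fix $b\notin F$. Let $y\in\CC$ minimize $\max_{z\in F}|y-h(z)|/|b-z|$, and let $\lambda$ be the minimal value. We claim that $\lambda<1$. Assume $\lambda>0$, and let $F_0\subset F$ be the compact set where the maximum is attained. The point $y$ lies in the convex hull of $h(F_0)$, since otherwise moving $y$ slightly towards that hull would decrease the maximum. So $y=\sum_jt_jh(z_j)$ is a convex combination with $t_j>0$ and distinct points $z_j\in F_0$. There are at least two of them, because $\lambda>0$. Then
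\begin{align*}
\lambda^2\sum_jt_j|b-z_j|^2&=\sum_jt_j|y-h(z_j)|^2=\frac12\sum_{j,k}t_jt_k|h(z_j)-h(z_k)|^2
\\
&<\frac12\sum_{j,k}t_jt_k|z_j-z_k|^2\leq\sum_jt_j|b-z_j|^2,
\end{align*}
which proves the claim.

Let $D_b$ be the open disk of center $b$ and radius $(1-\lambda)\dist(b,F)$. For $b'\in D_b$ and $z\in F$ we have $|b'-z|\geq\lambda|b-z|\geq|y-h(z)|$. So the map equal to $h$ on $F$ and to $y$ on $D_b$ is $1$-Lipschitz. Extend it to $\CC$ by Kirszbraun's theorem, and compose with the projection onto a fixed closed disk containing $h(F)$. This gives a $1$-Lipschitz extension $H_b$ of $h$ which is constant on $D_b$ and bounded independently of $b$.

Choose a sequence $(b_n)_{n\geq1}$ such that the disks $D_{b_n}$ cover $\CC\setminus F$, and set $H=\sum_n2^{-n}H_{b_n}$. This is a bounded $1$-Lipschitz extension of $h$. If $z\neq z'$ and $z\in D_{b_n}$, then $H_{b_n}$ is constant on an initial part of the segment $[z,z']$, so $|H_{b_n}(z)-H_{b_n}(z')|<|z-z'|$. Hence $|H(z)-H(z')|<|z-z'|$ for all $z\neq z'\in\CC$.
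\end{proof}

\end{document}
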